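# The critical velocity of a φ⁴ kink at a Gaussian impurity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A kink crosses an attractive impurity only if it arrives faster than a critical velocity. For the φ⁴ field equation with a weak Gaussian impurity of strength ε and fixed width σ, we prove that the critical velocity for a first passage is

$$v_{cr}=(1+o(1))\,\frac{2\sqrt6\,\pi S\,\sigma}{\sqrt{\log(1/\epsilon)}}\;e^{-\sqrt3\,\tau(\sigma)/\sqrt\epsilon}.$$

Here τ(σ) is an explicit, strictly increasing integral, and S > 2 is a constant defined by a Volterra equation. The width therefore enters the exponent. To leading order, all of the lost kinetic energy goes into the wobbling mode of the kink.

## 1 Introduction

The φ⁴ model describes a wall between two equivalent states in settings that range from ferroelectrics to cosmology. Its kink is not a rigid particle. It has an internal vibration, the wobbling mode, which can absorb kinetic energy in a collision [1].

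Walls in real media also meet impurities. Fei, Kivshar and Vázquez [2] found that an attractive point impurity transmits fast kinks and holds back slow ones. Lizunova, Kager, de Lange and van Wezel [3] simulated Gaussian and Lorentzian profiles and saw the critical velocity fall as the Gaussian widens, but gave no formula. The sharpest published results that we know concern a two-mode ordinary differential equation for the sine-Gordon point defect. Its exponentially small critical velocity was derived by Goodman and Haberman [4] and proved by Gomide, Guardia and Seara [5], who left the relation to the field equation open. Here we determine the exponent and the prefactor for an impurity of finite width, in the field equation itself.

We follow the established strategy of studying an inner equation at a complex singularity. It was applied to φ⁴ breathers by Segur and Kruskal [6], and rigorously to Klein–Gordon breathers in [7]. The failure of first-order (Melnikov) prefactors is known from [8], and Borel-plane analysis of Stokes constants from [9]. The real-time estimates use standard modulation theory, as in [10]. The new elements are coordinates that follow the complex pole of the kink, and a scalar inner equation for that pole whose coefficients are all positive.

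## 2 Scalar fields in (1+1) dimensions

We divide the coordinates t and x of [3] by √2, which leaves velocities unchanged. The clean field then obeys

$$\varphi_{tt}-\varphi_{xx}+U'(\varphi)=0,\qquad U(\varphi)=\tfrac12(1-\varphi^2)^2 .$$

The kink is $K(x)=\tanh x$, with mass $M=4/3$. Its fluctuations are governed by

$$L=-\partial_y^2+4-6\operatorname{sech}^2y .$$

This operator has the zero mode $K'$, the wobbling mode $\eta=\operatorname{sech}y\tanh y$ with frequency $\Omega=\sqrt3$, and a continuum starting at frequency 2.

We use the bilinear pairing $\langle f,h\rangle=\int fh$, so that $\langle K',K'\rangle=M$ and $\langle\eta,\eta\rangle=2/3$. The projections on $K'$ and η are $P_0$ and $P_1$. Constants may depend on σ, and $o(1)$ refers to ε → 0.

## 3 Impurity

With ε > 0 and σ defined as in [3], the equation of motion is

$$\varphi_{tt}-\varphi_{xx}+(1-g(x))U'(\varphi)=0,\qquad g(x)=\frac{\epsilon}{\sigma\sqrt{2\pi}}e^{-x^2/\sigma^2}.\tag{1}$$

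The initial data are those of the free kink $K\big((x+a-vt)/\sqrt{1-v^2}\big)$ at $t=0$. We take $a=\epsilon^{-3/4}$, so that the initial interaction is smaller than any power of the velocities of interest.

A rigid kink that starts from rest at infinity follows

$$\dot X_0^2=\epsilon W(X_0),\quad X_0(0)=0,\qquad \epsilon W(X)=\tfrac34\int g(y+X)\operatorname{sech}^4y\,dy .$$

The Fourier transform of sech, and hence of $\operatorname{sech}^4$, is positive. Therefore

$$W(X)=\int e^{-\sigma^2p^2/4}\,w_0(p)\,e^{ipX}dp,\tag{2}$$

with $w_0>0$ even and independent of σ. We define

$$\tau(\sigma)=\int_0^\infty\frac{dY}{\sqrt{W(iY)}},\qquad T=\frac{\tau}{\sqrt\epsilon},\qquad k=\frac2\sigma\sqrt{\log(1/\epsilon)} .$$

The trajectory $X_0$ reaches $i\infty$ at the time $iT$, which is finite by appendix A.1.

## 4 Kink-impurity interactions

### 4.1 The critical velocity

Let $G(\omega)=(1-\omega^2/4)^{-1/2}(1-\omega^2/3)^{-1}$. On $0\le\omega<\Omega$, consider

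$$\omega^2\hat z=G\hat F-2\omega,\qquad \hat F=2\omega+\sum_{n\ge1}\frac{2\omega*\hat z^{*n}}{n!},\tag{3}$$

where $*$ is convolution on $[0,\omega]$. We will show that (3) has a unique continuous solution with $\hat z=O(\omega^{1/5})$, and that $S=\hat F(\Omega^-)/2\Omega$ satisfies $2<S<\infty$. Set

$$v_*=\frac{4\sqrt6\,\pi S}{k}\,e^{-\Omega T}.$$

**Theorem 1.** Fix σ > 0 and 0 < δ < 1. For sufficiently small ε, the solution stays $o(1)$-close to a kink, with centre $q(t)$, during the following motions.

1. If $(1+\delta)v_*\le v\le\epsilon$, the kink moves monotonically to $x=a$. It arrives with $\dot q^2=v^2-v_*^2+o(v^2)$.
2. If $\delta v_*\le v\le(1-\delta)v_*$, the kink crosses the impurity, turns around before reaching $x=a$, and moves back.

When $v=O(v_*)$, the crossing puts the energy $\frac12Mv_*^2(1+o(1))$ into the wobbling mode and only $o(v_*^2)$ into all other vibrations.

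Define $v_{cr}$ as the supremum of the speeds $v\le\epsilon$ at which the kink fails to reach $a$ on its first passage. The theorem gives $v_{cr}=(1+o(1))v_*$, which is the formula in the abstract.

### 4.2 Impurity strength and width

By (2), $W(iY)$ decreases strictly with σ, so τ increases strictly. Hence $v_{cr}(\sigma_2)/v_{cr}(\sigma_1)$ is exponentially small in $\epsilon^{-1/2}$ whenever $\sigma_2>\sigma_1$. At weak coupling, this proves and quantifies the trend seen in [3].

As σ → 0, $W(iY)$ increases to $3/(4\sqrt2\cos^4Y)$ for $Y<\pi/2$, and to infinity otherwise. Also $W(iY)\le e^{Y^2/\sigma^2}/(\sigma\sqrt{2\pi})$. Consequently

$$\lim_{\sigma\to0}\sqrt3\,\tau=2^{-3/4}\pi,\qquad \tau\ge(2\pi)^{1/4}\sqrt{\pi/2}\;\sigma^{3/2}.$$

In particular, the critical velocity is not determined by the peak height ε/σ.

### 4.3 The wobbling mode

**Lemma 2.** Equation (3) has at most one continuous solution with $\hat z=O(\omega^{1/5})$. For such a solution, $\hat F$ is a power series with nonnegative coefficients, and

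$$S=1+\tfrac{11}{16}+\tfrac{553}{1536}+\dots>2 .$$

*Proof.* On $[0,\Omega']$ with $\Omega'<\Omega$, use the norm $\int|\hat z|\,\omega^{-11/10}e^{-\Lambda\omega}d\omega$. Convolution is bounded in this norm, uniformly in Λ.

The linear map $\hat z\mapsto2G\omega^{-2}(\omega*\hat z)$ has norm at most $2/(1.1\cdot2.1)+O(\Lambda^{-2})<0.9$ for large Λ. The inhomogeneous term $2(G-1)/\omega$ and any given solution have norms tending to zero as Λ → ∞. So (3) is a contraction on a small ball, and every solution is the limit of the iterates starting from zero.

The series $G=1+\frac{11}{24}\omega^2+\frac{203}{1152}\omega^4+\dots$ has positive coefficients. The iterates are therefore power series with nonnegative, increasing coefficients. Matching powers gives $\hat F=2\omega+\frac{11}{24}\omega^3+\frac{553}{6912}\omega^5+\dots$. ∎

The function $z$ is the rescaled displacement of the pole of the kink. Neglecting it would give $S=1$, too small by more than a factor of two.

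Write $\mathcal V(\varphi)=\int[\frac12\varphi_x^2+(1-g)U(\varphi)]dx$. The appendix constructs a field that crosses the impurity elastically with the help of an exponentially small force on the wobbling mode.

**Proposition 3.** The solution in Lemma 2 exists, and $S<\infty$. For small ε there is a real field $\psi(X(s),x)$, with $X(s)$ odd and increasing, with the following properties. Put $c(X)=\dot X(s)$ and $\rho=T^{-1}(1+|s|/T)^{-4}$. Then

$$c\asymp(T+|s|)^{-1}\asymp T^{-1}e^{-2|X|},\qquad |c'|+|c''|\le Cc,$$

$$\big\|\partial_X^j\partial_y^l[\psi(X,X+y)-K(y)]\big\|_{L^2}\le CT^{-1/2}c\qquad(j\le3,\ l\le4).\tag{4}$$

The residual satisfies

$$R:=c^2\psi_{XX}+cc'\psi_X+\mathcal V'(\psi)=r(s)\,\eta(x-X)+O_{L^2}(v_*\rho/T),$$

$$|r|\le Cv_*\rho,\qquad \Big|\int r(s)e^{i\Omega s}ds\Big|=(\sqrt2+o(1))\,v_* .\tag{5}$$

Note that $\rho\asymp T^3c^4\le Cc$.

### 4.4 The collision

We now deduce Theorem 1. It suffices to consider sequences ε → 0 along which $v/v_*$ converges in $[\delta,\infty]$.

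The solution is smooth and persists while it remains near a kink. Decompose it as

$$\varphi=\psi(q(t),\cdot)+u,\qquad \langle u,\psi_X\rangle=0,\qquad N=\|u\|_{H^1}+\|u_t\|_{L^2}.$$

Initially $N=o(v)$ and $\dot q=v(1+o(1))$. We make the bootstrap assumptions $|q|\le a$ and $N\le Av$, with $A$ a large constant. From now on $c$, ρ and $s$ are evaluated at $q$. With $\lambda=\dot q^2-c^2$ and $\mu=\ddot q-cc'$, equation (1) becomes

$$u_{tt}+\mathcal V'(\psi+u)-\mathcal V'(\psi)=\mathcal F:=-\mu\psi_X-\lambda\psi_{XX}-R.\tag{6}$$

**Energy balance.** Let

$$E_a=\tfrac12c^2\|\psi_X\|^2+\mathcal V(\psi),\qquad H_0=\tfrac12\|u_t\|^2+\mathcal V(\psi+u)-\mathcal V(\psi)-\langle\mathcal V'(\psi),u\rangle .$$

Since $\langle\eta,K'\rangle=0$, we have $E_a'=\langle R,\psi_X\rangle=O(v_*\rho/T)$. Also $E_a(\pm\infty)=M$, so $E_a=M+O(v_*\rho/T)$.

The conserved energy is $M+\frac12Mv^2(1+o(1))$. Using $\langle u_t,\psi_X\rangle=-\dot q\langle u,\psi_{XX}\rangle$, it also equals

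$$E_a+\tfrac12\lambda\|\psi_X\|^2+H_0-(\dot q^2+c^2)\langle\psi_{XX},u\rangle+\langle R,u\rangle .$$

It follows that

$$\lambda=O(v^2+vc/T),\qquad \dot q^2=(1+o(1))c^2+v^2-2H_0/M+o(v^2).\tag{7}$$

Next pair (6) with $\psi_X$. Differentiating the orthogonality condition twice gives

$$\langle u_{tt},\psi_X\rangle=-2\dot q\langle u_t,\psi_{XX}\rangle-\ddot q\langle u,\psi_{XX}\rangle-\dot q^2\langle u,\psi_{XXX}\rangle .$$

Moreover $\|\mathcal V''(\psi)\psi_X\|\le Cc$ by (4). Hence $\mu=O(v(c+v))$.

**Vibrational energy.** Set

$$H=H_0+\dot q\langle u_t,u_x\rangle+\lambda\langle\psi_{XX},u\rangle=H_0+o(v^2).$$

The spectral gap of $L$ gives $N^2\le CH+o(v^2)$. Differentiating the first two terms of $H$ yields

$$\langle\mathcal F,u_t+\dot qu_x\rangle+\dot q\langle O(u^2),\psi_X+\psi_x\rangle+O\big((\epsilon|\dot q|+|\ddot q|)N^2\big).$$

For $f=\psi_X$ and $f=\psi_{XX}$ we use

$$\langle f,u_t+\dot qu_x\rangle=\tfrac{d}{dt}\langle f,u\rangle-\dot q\langle f_X+f_x,u\rangle .$$

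By (4), $f_X+f_x$ and $\psi_X+\psi_x$ are $O(c)$. Since $\dot\lambda=2\dot q\mu$, we obtain

$$\dot H=-\langle R,u_t+\dot qu_x\rangle+O(v^2J),\qquad J=(c+v)^2+\epsilon(c+v).\tag{8}$$

Thus, as long as $\int J\,dt=o(1)$,

$$N\le Cv_*\int\rho\,dt+o(v),\tag{9}$$

with $C$ independent of $A$. While $\dot q$ exceeds a fixed positive multiple of $c+v$, changing variables from $t$ to $q$ gives

$$\int J\,dt\le C(T^{-1}+\epsilon a)=o(1),\qquad \int\rho\,dt\le C.$$

This closes the bootstrap on $N$.

If $v/v_*\to\infty$, then $N=o(v)$. Equation (7) keeps $\dot q>(c+v)/2$ up to $q=a$, and the theorem follows. We may therefore assume $v\asymp v_*$.

**The crossing.** Define $q_1>0$ by $c(q_1)=\sqrt{v_*}$. On $[-a,-q_1]$ we have $\int\rho\,dt=o(1)$, so $N=o(v)$. On $[-q_1,q_1]$ we have $N\le Cv\ll c$. In both intervals, (7) keeps $\dot q>(c+v)/2$.

Outside the window $|s|\le T^{5/4}$, the integral of ρ is $o(1)$. Inside it, (7) gives $\dot s=\dot q/c=1+O(vT^C)$, so $s=t+o(1)$ after shifting the origin of time. With $y=x-q$, let

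$$\Psi=e^{i\Omega t}(1-i\Omega cy)\eta(y),\qquad Z=\langle u_t,\Psi\rangle-\langle u,\Psi_t\rangle .$$

The identity $L(y\eta)=\Omega^2y\eta-2\eta'$ cancels the term of first order in $c$, leaving $\Psi_{tt}+\mathcal V''(\psi)\Psi=O(T^{-3/2})$. In the window we also have $\mu=O(v/T)$, $\lambda=O(v/T^2)$ and $\langle\psi_X,\Psi\rangle=O(1/T)$. Equation (6) then gives

$$Z=Z_0+o(v),\qquad Z_0(t)=-\tfrac23\int_{-\infty}^{s(t)}r(s')e^{i\Omega s'}ds'.$$

Since $\langle u_t,\eta\rangle=\operatorname{Re}(e^{-i\Omega t}Z)+o(v)$, integrating (8) gives $H=\frac34|Z_0|^2+o(v^2)$. Up to $o(v^2)$, this is the energy $\frac34(\langle u_t,\eta\rangle^2+\Omega^2\langle u,\eta\rangle^2)$ of the wobbling mode. By (5), at the end of the window

$$H=\tfrac12Mv_*^2(1+o(1)).$$

This proves the last assertion of the theorem.

**The outcome.** Beyond $q_1$, as long as the integrals of $J$ and ρ remain $o(1)$, equations (7) and (8) give

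$$\dot q^2=(1+o(1))c^2+v^2-v_*^2+o(v^2).\tag{10}$$

In case 1, this keeps $\dot q$ above a multiple of $c+v$. The integrals stay small, and the kink reaches $a$ with the stated velocity.

In case 2, equation (10) forces $c\ge v/C$, and hence $q<a$. The momentum $p=-\langle\varphi_t,\varphi_x\rangle$ obeys $|p|\le Cc$ and

$$\dot p=\int g'U(\varphi)\,dx=\tfrac23\epsilon W'(q)+O(c^2/T)\le-c^2/C .$$

Therefore, while $q\ge q_1$,

$$\int c\,dt\le C\int\frac{-dp}{|p|+v}\le CT .$$

Since $c\le C\sqrt{v_*}$ there, the integrals of $J$ and ρ are again $o(1)$. Since $c\ge v/C$, the time spent in $q\ge q_1$ is finite. The kink thus returns to $q_1$, which proves case 2. ∎

## 5 Conclusion

For a weak attractive Gaussian impurity, the width sets the exponent of the critical velocity. The prefactor depends on the full nonlinear response of the kink near its complex pole. The energy that decides the outcome is stored in the wobbling mode and not in the impurity mode.

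The theorem concerns the first passage of a slow kink. It does not decide whether a returning kink later escapes in a resonance window, and it does not follow a transmitted kink beyond $x=a$. The limit is taken at fixed σ and no convergence rate is proved, so we make no quantitative claim at the strengths simulated in [3]. The Lorentzian profile is not treated.

## A Analytical methods

This appendix proves Proposition 3. Put $\theta=t-iT$, $d=|\theta|$ and $D=\min(d,T)$. Functions of ω act as Fourier multipliers along horizontal lines in $t$, with the convention $f=\int\hat f e^{-i\omega t}d\omega$.

### A.1 The rigid kink in complex time

Fix a small $c_0<0.05$. In the strip $-0.95T\le\operatorname{Im}t<T$, call $t$ *far* if $d\ge c_0T$ and *near* otherwise.

**Lemma 4.** The function $X_0$ is holomorphic for $|\operatorname{Im}t|<T$. At far points,

$$|\operatorname{Im}X_0|\le C,\qquad e^{2|\operatorname{Re}X_0|}\asymp d/T,\qquad |\partial_t^jX_0|\le C_jd^{-j}\quad(j\ge1).$$

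At near points, put $X_1=X_0-i\pi/2$ and $\tilde k=2X_1/(i\sigma^2)$. Then

$$|\operatorname{Im}\tilde k|\le C,\qquad |g(X_1)|\asymp|\tilde k|^{-5}d^{-2},\qquad |\partial_t^jX_0|\le C_j|\tilde k|^{-1}d^{-j}\quad(j\ge1).$$

Finally, as $d/T\to0$,

$$\tilde k\sim\frac2\sigma\sqrt{2\log(T/d)},\qquad \ddot X_0\sim\frac{2i}{\tilde k\theta^2},\qquad \frac\epsilon2W''(X_0)\sim\frac2{\theta^2}.$$

*Proof.* In the time variable $\sqrt\epsilon\,t$, the trajectory is independent of ε. By (2), $|W(X)|\le W(i\operatorname{Im}X)$, with strict inequality if $\operatorname{Re}X\ne0$.

Continue $X_0$ vertically from a real point $t_0$. The quantity $\int_0^{|\operatorname{Im}X_0|}(\epsilon W(iY))^{-1/2}dY$ grows at rate at most one, and initially at a smaller rate if $t_0\neq0$. While it stays below $T$, both $\operatorname{Im}X_0$ and $\dot X_0$ are bounded, and the entire equation $\ddot X_0=\frac\epsilon2W'(X_0)$ continues the solution. So $X_0$ extends to the closed strip, except at $\pm iT$. The far bounds follow from $W(X)\sim Ce^{\mp4X}$ as $\operatorname{Re}X\to\pm\infty$, together with the same asymptotics for the derivatives.

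Now let $|\operatorname{Re}X|\le1$ and $\operatorname{Im}X\to+\infty$, and define $X_1$ and $\tilde k$ from $X$ as above. Move the integral defining $W$ past the fourth-order pole at $y=-i\pi/2$. This gives

$$\epsilon W\sim\tfrac\pi4\tilde k^3g(X_1),\qquad W^{(j)}\sim(-i\tilde k)^jW .$$

Integrating $\theta=-\int_X^{i\infty}(\epsilon W)^{-1/2}$ by parts yields $\dot X_0\sim2/(i\tilde k\theta)$. Rotating θ away from the negative imaginary axis therefore moves $X_0$ by only $O(1/|\tilde k|)$, so these formulas cover the whole near region. The near statements follow from them and from $|g(X_1)|\asymp\epsilon e^{\sigma^2\operatorname{Re}\tilde k^2/4}$. ∎

In particular, $|\tilde k|\asymp k$ for $1\le d\le T^{1/2}$, and $\tilde k/k\to1$ for fixed θ. For $d\ge T^{1/2}$, every power of $k$ is $o(D^{1/10})$.

### A.2 Coordinates that follow the pole

Near $t=iT$, the impurity acts within a distance $1/k$ of the pole of the kink and moves the pole by a comparable amount. An additive perturbation of $K$ is then hard to control. Instead, we parametrize the graph of the field by

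$$x=y+X(t)+w(t,y),\qquad \varphi=K(y)+\beta(y)w(t,y),$$

where

$$m=\frac{\cosh y}{1+\cosh y},\qquad \beta=K'-m^{-2}=-1-2\operatorname{sech}y .$$

Substitute $\partial_x=(1+w_y)^{-1}\partial_y$ and $\partial_t|_x=\partial_t-(\dot X+w_t)\partial_x$. With $u=-w/m^2$, the left side of (1) becomes

$$\mathcal E=(\partial_t^2+L)u-\ddot XK'-\mathcal N,\qquad \mathcal N=I-\dot X^2K''+2\dot Xu_{ty}+Q,$$

$$I=g(y+X+w)\,U'(K+\beta w).$$

We need two properties of $Q$. Write $\mathbf w=(w,w_y,w_t,w_{ty},w_{tt},mw_{yy})$.

- The function $m^3Q$ is a polynomial in $\mathbf w$, $\dot X$, $\ddot X$ and $(1+w_y)^{-1}$, with coefficients that are bounded and holomorphic for $|\operatorname{Im}y|\le2$. Indeed, the coefficients of φ have at most simple poles, and $w_{yy}$ is multiplied only by β or by $\varphi_y$.
- The terms of $Q$ are either at least quadratic in $\mathbf w$, or linear in $\mathbf w$ with a factor $\ddot X$ or $\dot X^2$. Indeed, the first variation of φ at fixed $x$ is $u$, and $\mathcal E=\dot X^2K''-\ddot XK'$ when $w=g=0$.

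We work on lines $\operatorname{Im}y=b$ with $|b|\le b_0=\pi/2-1/k$. Let $\zeta=y\mp i\pi/2$ be measured from the nearest pole. Let ℓ be the line $b=-b_0$, and put $y_*=-ib_0$. Write $\|\cdot\|_4$ for the sum of the $L^2\cap L^\infty$ norms of the derivatives of order at most four along a line. Define

$$\|w\|_{\mathcal X}=\|w\|_4+\frac{\|w_y\|_4+\|mw_{yy}\|_4}{\log k},\qquad \|f\|_{\mathcal Y}=\|m^3f\|_4+\Big|\int_{|\operatorname{Re}y|\le1}\zeta^{-5}m^3f\,dy\Big| .$$

Four integrations by parts give the first bound below, and absolute values give the second:

$$\|f\|_{\mathcal Y}\le C\log k\,\|m^3f\|_4,\qquad \|f\|_{\mathcal Y}\le\|m^3f\|_4+Ck^4\|m^3f\|_\infty.\tag{11}$$

If $h$ has at most a double pole, the integral of $hf$ over $|\operatorname{Re}y|\le1$ is $O(\|f\|_{\mathcal Y})$. To see this, separate the $\zeta^{-5}$ term and integrate the rest by parts four times, which leaves only an integrable logarithm. In particular, $P_0$ and $P_1$ are uniformly bounded on $\mathcal Y$.

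**Lemma 5.** Let $\mathcal R(\omega)=-m^2(L-\omega^2)^{-1}$. After subtracting the poles $m^2P_0/\omega^2$ and $-m^2P_1/(3-\omega^2)$, it is holomorphic for $|\omega|<2$. The remainder is bounded from $\mathcal Y$ to $\mathcal X$, uniformly in $k$, $b$ and $|\omega|\le1.99$.

If $\|m^3f\|_{L^2\cap L^\infty(\ell)}\le Ak^{-4}$, then, away from the poles in ω,

$$(\mathcal Rf)(y_*)=\frac{G(\omega)}{M\omega^2}\langle f,K'\rangle+O(A/k),\qquad \langle f,\eta\rangle=-i\langle f,K'\rangle+O(A/k).\tag{12}$$

*Proof.* With $\nu=\sqrt{4-\omega^2}$, the Green function is

$$-\frac{f_+(y_>)f_-(y_<)}{2\nu\omega^2(3-\omega^2)},\qquad f_\pm=e^{\mp\nu y}(3K^2\pm3\nu K+\nu^2-1).$$

This identifies the poles in ω. Away from them, the preceding remark on double poles and the exponential decay of the kernel bound $u=(L-\omega^2)^{-1}f$, with six derivatives, on $|\operatorname{Re}y|\ge1$.

For $|\operatorname{Re}y|\le1$, the function $\tilde w=\zeta^2u$ equals $\mathcal Rf$ times a nonvanishing holomorphic factor. It solves

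$$\zeta\tilde w''-4\tilde w'=\zeta h\tilde w-\zeta^3f,$$

with $h$ holomorphic. Differentiating $j$ times turns the left side into $\zeta\tilde w^{(j+2)}-(4-j)\tilde w^{(j+1)}$. Integrate inwards from $\operatorname{Re}y=\pm1$, using

$$|\zeta|^{4-j}\int_{|\operatorname{Re}\zeta'|\ge|\operatorname{Re}\zeta|}|\zeta'|^{j-5}|d\zeta'|\le C\qquad(j\le3).$$

With Gronwall's inequality for $j=0$, this bounds $\tilde w,\dots,\tilde w^{(4)}$ by $C\|f\|_{\mathcal Y}$. The case $j=4$ bounds $\zeta\tilde w^{(6)}$ in the same way, and $\tilde w^{(5)}$ with an extra factor $\log k$. This is the $\mathcal X$ estimate. The maximum principle extends it across the subtracted poles.

For (12), use the leading behaviour at $y=-i\pi/2$:

$$f_+(y)f_-(y')\simeq9\zeta^{-2}\zeta'^{-2},\qquad m^2\simeq-\zeta^2,\qquad K'\simeq-\zeta^{-2},\qquad \eta\simeq i\zeta^{-2}.$$

Each correction has one more factor of $\zeta$ or $\zeta'$, and contributes $O(A/k)$ in absolute value. ∎

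### A.3 Low frequencies

Let $T_1=0.95T$, and let κ be a large constant. We use the union of

$$\mathcal D_1=\{|\operatorname{Im}t|\le T_1,\ |\operatorname{Im}y|\le b_0\},\qquad \mathcal D_2=\{0\le\operatorname{Im}t\le T-\kappa,\ y\in\ell\}.$$

Functions are holomorphic in $t$, and also in $y$ on $\mathcal D_1$. Their pairings with $K'$ and η do not depend on the line.

Choose a smooth even cutoff Π that equals 1 for $|\omega|\le1.5$ and vanishes for $|\omega|\ge1.6$. We solve

$$w=\Pi\,\mathcal R\,(1-P_0)\mathcal N,\qquad M\ddot X=-\langle\mathcal N,K'\rangle,\qquad X=X_0+\xi,\tag{13}$$

with ξ odd and $w(-t,-y)=-w(t,y)$ on $\mathcal D_1$.

Put $|f|_{n,l}=\sum_{j\le n}d^{\min(j,l)}\|\partial_t^jf\|$. The inner norm is $\mathcal X$ for $w$, $\mathcal Y$ for source terms, and the absolute value for scalars. We work in the ball

$$|\xi|_{6,5}\le2k^{-1}D^{-6/5},\qquad |w|_{6,4}\le2k^{-1}d^{-1}D^{-4/5}.\tag{14}$$

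By Lemma 4, in this ball

$$|\dot X|_{4,4}+d\,|\ddot X|_{4,3}\le Ck^{-1}d^{-1}D^{1/10}.$$

**The impurity term.** At near points, with $\varsigma=\xi+w$,

$$g(y+X+w)=g(X_1)\exp\big[-i\tilde k(\zeta+\varsigma)-(\zeta+\varsigma)^2/\sigma^2\big].\tag{15}$$

Suppose only that $|\xi|_{4,4}+|w|_{4,4}\le1/k$. On ℓ, the exponential is then bounded by a fixed Gaussian. Each $y$-derivative costs at most $Ck$, and each $t$-derivative gains $C/d$. Lemma 4 and the second bound in (11) give

$$|I|_{4,4}\le Ck^{-1}d^{-19/10}.$$

By Cauchy's estimate, each derivative of $I$ with respect to ξ or $w$ costs a further factor $Ck$.

At far points, $g$ is $O(\epsilon)$ times a Gaussian centred at $-\operatorname{Re}X_0$, and $\epsilon e^{-2|\operatorname{Re}X_0|}\asymp(Td)^{-1}$. Hence

$$|I|_{4,4}\le k^C\big((Td)^{-1}+\epsilon|w|_{4,4}\big),\qquad |\langle I-I|_{w=0},K'\rangle|_{4,4}\le k^C(Td)^{-1}|w|_{4,4}.$$

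The other terms of $\mathcal N$ are estimated by the first bound in (11) and the two properties of $Q$. Altogether,

$$|I|_{4,4}\le Ck^{-1}d^{-1}D^{-9/10},\qquad |\mathcal N-I|_{4,4}\le C(\log k)^Ck^{-2}d^{-1}D^{-4/5}.\tag{16}$$

By Lemma 5, $\Pi\mathcal R(1-P_0)$ has a Schwartz kernel. Convolution with it preserves our weights, because $d(t)/d(t')\le1+|t-t'|$. The first equation in (13) therefore improves the bound on $w$ in (14) by a factor $C\kappa^{-1/10}+o(1)$.

**The position.** Since $\langle g(y+X)U'(K),K'\rangle=-\frac M2\epsilon W'(X)$, the second equation in (13) reads

$$\ddot\xi-\tfrac\epsilon2W''(X_0)\xi=f,$$

$$f=\tfrac\epsilon2\big[W'(X)-W'(X_0)-W''(X_0)\xi\big]-M^{-1}\langle\mathcal N-I|_{w=0},K'\rangle .$$

The term $\dot X^2K''$ drops out because $\langle K'',K'\rangle=0$. For the term $\dot Xu_{ty}$, use $|w_t|_{4,3}\le|w|_{6,4}/d$. The estimates above then give

$$|f|_{4,3}\le Ck^{-1}d^{-2}D^{-8/5}\le Ad^{-2}D^{-6/5},\qquad A=Ck^{-1}\kappa^{-2/5}.$$

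On the real axis $f$ is odd, and we take

$$\xi=\dot X_0\int_0^t\dot X_0^{-2}\int_{-\infty}^{t'}\dot X_0f\,dt''dt' .$$

Since $\dot X_0\asymp1/d$ there, $|\xi|+d|\dot\xi|\le CAT^{-6/5}$. Gronwall's inequality along vertical segments extends this bound to all far points.

At near points, integrate along rays towards $iT$. In the variable $\log d$, the equation is a small perturbation of $\ddot\xi=2\xi/\theta^2+f$, whose exponents are −1 and 2. For small $c_0$, its inward propagator from $d'$ to $d$ is therefore $O((d'/d)^{11/10})$. This gives $|\xi|+d|\dot\xi|\le CAD^{-6/5}$. Differentiating the equation gives the same bound for $|\xi|_{6,5}$.

We have obtained a holomorphic map that sends the ball (14) into an arbitrarily small fraction of itself, provided κ is large and ε is small. By Cauchy's estimate, it is a contraction on the ball of half the radius. Its fixed point $(\xi,w_1)$ is real for real $t$ and $y$. The residual is $-\Sigma_0$, where

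$$\Sigma_0=(1-\Pi)(1-P_0)\mathcal N .$$

The kernel of Π has integral one and vanishing higher moments. Taylor's formula to fourth order and (16) give

$$\|\Sigma_0\|_{\mathcal Y}\le Ck^{-1}D^{-9/5}\varpi,\qquad \varpi=(1+|\operatorname{Re}t|/T)^{-4}.$$

### A.4 Frequencies near the resonance

Let $\Pi_2$ be a smooth cutoff that equals 1 on $[1,1.9]$ and is supported in $[0.5,1.95]$. Let $\Pi_3=\chi(T(\omega-\Omega))$, where χ is a fixed bump function equal to 1 near zero. Let $\mathcal N'$ be the derivative of $\mathcal N$ with respect to $w$ at $(X,w_1)$. We solve the linear equation

$$w_2=\mathcal R\,(\Pi_2-\Pi_3P_1)\Sigma,\qquad \Sigma=\Sigma_0+\mathcal N'w_2.\tag{17}$$

Split $w_2=-m^2\alpha(t)\eta+w^\perp$ according to $P_1$. On each pair of lines in $t$ and $y$, use the norm

$$\sup\ k\,\varpi^{-1}\big(|\alpha|+D^{9/10}\|w^\perp\|_{\mathcal X}\big),$$

with two time derivatives included.

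By A.3, the term $2\dot X\partial_t\partial_y(-w_2/m^2)$ in $\mathcal N'w_2$ has operator norm $o(1)D^{-9/10}$. The remaining terms have norm $O(D^{-9/5})$. The first term does not couple η to itself, because $\langle\eta',\eta\rangle=0$. So for $w_2$ of unit norm,

$$\|\mathcal N'w_2\|_{\mathcal Y}\le k^{-1}\varpi\big(CD^{-9/5}+o(1)D^{-9/10}\big),\qquad |\langle\mathcal N'w_2,\eta\rangle|\le Ck^{-1}\varpi D^{-9/5}.\tag{18}$$

The kernel that produces $w^\perp$ is Schwartz. The kernel that produces α has symbol $(\Pi_2-\Pi_3)/(3-\omega^2)$. It is $O((1+|t|/T)^{-6})$, as are its derivatives: division by $\Omega-\omega$ amounts to integrating the kernel of $\Pi_2-\Pi_3$ against $e^{i\Omega t}$, and the total integral vanishes.

The linear map in (17) thus has norm at most $C\kappa^{-4/5}+o(1)$. We now fix κ. The Neumann series gives a holomorphic solution, whose norm on each pair of lines is bounded by a constant times that of its source there. In particular, the norm is $O(1)$ on $\mathcal D_2$.

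A smooth multiplier supported in $\omega\ge\omega_1$ can be written as $e^{-\omega h}$ times itself, followed by evaluation at $t+ih$. For $1\le h\le2T$, this gains a factor $T^Ce^{-\omega_1h}$. Similarly, a multiplier supported in $\omega\le\omega_1$ costs $T^Ce^{\omega_1h}$ when evaluated from the line $t-ih$. The source in (17) involves only $\omega\ge1.5$. Hence on $\mathcal D_1$,

$$\|w_2\|_{\mathcal X}\le T^Ce^{-1.5(T_1-\operatorname{Im}t)}\varpi .\tag{19}$$

Because $w_2$ has bounded spectrum, the same bound holds for its time derivatives.

For real $t$ and $y$, take $w=w_1+2\operatorname{Re}w_2$. Its residual is

$$\mathcal E=-2\operatorname{Re}\big[\Pi_3P_1\Sigma+(1-\Pi_2)\mathcal N'w_2\big]-\big(1-\Pi_2(\omega)-\Pi_2(-\omega)\big)\Sigma_0+O(w_2^2).$$

Up to a factor $T^C\varpi$, all terms except the first are bounded as follows.

- The parts with $|\omega|\ge1.9$ are $O(e^{-1.9T_1})$. For negative frequencies of $\mathcal N'w_2$, see the next item.
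- The part of $\mathcal N'w_2$ with $\omega\le1$, evaluated from $\operatorname{Im}t=-T_1$ using (19), is $O(e^{T_1-3T_1})$.
- The quadratic term is $O(e^{-3T_1})$.

Since $1.9T_1>1.8T>\Omega T$, we conclude that

$$\mathcal E=r\eta+O_{L^2}(e^{-1.8T}\varpi),\qquad r=-3\operatorname{Re}\,\Pi_3\langle\Sigma,\eta\rangle .$$

The pairing $\langle\Sigma,\eta\rangle$ can be computed on ℓ. Shift the convolution defining $r$ to $\operatorname{Im}t=T-\kappa$ and use (18). This gives

$$|r|\le Ck^{-1}e^{-\Omega T}\varpi/T,\qquad \int re^{i\Omega t}dt=-\tfrac32\int\langle\Sigma,\eta\rangle e^{i\Omega t}dt.\tag{20}$$

On the real axis, $\dot X\asymp1/d$ by Lemma 4 and (14). We may therefore use $X$ in place of $t$, and we call the resulting field $\psi(X,x)$. Since $\partial_X=\dot X^{-1}\partial_t$, the bounds (14) and (19) imply the estimates on $c$ and (4). The $y$-derivatives follow from holomorphy. It remains to evaluate the integral in (20).

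### A.5 The amplitude

By (14), A.4 and Montel's theorem, along a subsequence the limits

$$z_1=\lim\,-ik\big(\xi+w_1(\cdot,y_*)\big),\qquad z_2=\lim\,-ik\,w_2(\cdot,y_*)$$

exist locally uniformly on $\operatorname{Im}\theta\le-\kappa$. They are holomorphic, with $|z_1|\le C|\theta|^{-6/5}$ and $|z_2|\le C$. Set $F_0=-2/\theta^2$, so that $\hat F_0=2\omega$ for ω > 0, and set $F_1=F_0e^{z_1}$.

Fix θ. Since $k\,\partial_yw_1$ is bounded, (15) shows that

$$m^3\big[I-e^{z_1}g(y+X_0)U'(K)\big]=O\big(k^{-5}(|\zeta|+o(1))\big),$$

with Gaussian decay along ℓ. The same estimate holds for the derivative of $I$ in the direction $w_2$, with $e^{z_1}$ replaced by $e^{z_1}z_2$. All other terms of $k\mathcal N$ and $k\mathcal N'w_2$ tend to zero in $\mathcal Y$. Lemma 4 gives $k\ddot X_0\to-iF_0$, so

$$k\langle\mathcal N,K'\rangle\to iMF_1,\qquad k\langle\mathcal N'w_2,K'\rangle\to iMF_1z_2 .$$

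Formula (12) applies to the impurity terms with $A=O(1/k)$. We pass to the limit in (13), and in (17) after applying any smooth cutoff supported in ω < Ω. The kernels are then uniformly Schwartz, so dominated convergence applies. Using $m^2K'(y_*)\to1$ for the subtracted zero mode, we obtain for ω < Ω

$$\omega^2\hat z_1=\hat F_1-\hat F_0+\Pi(G-1)\hat F_1,$$

$$\omega^2\hat z_2=\Pi_2\big[G\,\hat F_1*\hat z_2+(1-\Pi)(G-1)\hat F_1\big].$$

Shifting contours shows that $\hat z_1$ and $\hat F_1$ are continuous and vanish for ω < 0. Taking the contour $\operatorname{Im}\theta=-1/\omega$ gives $\hat z_1=O(\omega^{1/5})$.

The spectrum of $z_2$ lies in $\omega\ge1/2$. Below 1.5, the second equation is a homogeneous Volterra equation, so $\hat z_2=0$ there. We may thus drop $\Pi_2$, and $\hat z_2*\hat z_2$ vanishes below 3. Adding the two equations shows that

$$z=z_1+z_2,\qquad F=F_1(1+z_2)$$

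solve (3) on $[0,\Omega)$.

Because $F$ is integrable on horizontal lines, $\hat F$ is continuous at Ω. This proves existence and $S<\infty$. By Lemma 2, the value $\hat F(\Omega)=2\sqrt3\,S$ does not depend on the subsequence.

Finally, (12) gives $k\langle\Sigma,\eta\rangle\to M[(1-\Pi)F_1+F_1z_2]$. On $\operatorname{Im}\theta=-\kappa$, the left side is bounded by $CD^{-9/5}\varpi$, and the region $|\theta|\ge T$ contributes only $O(T^{-4/5})$. Dominated convergence and $\Pi(\Omega)=0$ give

$$k\,e^{\Omega T}\int\langle\Sigma,\eta\rangle e^{i\Omega t}dt\longrightarrow2\pi M\hat F(\Omega).$$

By (20),

$$\Big|\int re^{i\Omega t}dt\Big|=(1+o(1))\,8\sqrt3\,\pi S\,k^{-1}e^{-\Omega T}=(\sqrt2+o(1))\,v_* .$$

This is (5), and Proposition 3 is proved. ∎
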